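\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.05in]{geometry}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{comparison}[theorem]{Comparison Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\vke}{v_{\mathrm{KE}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}

\title{K\"ahler--Einstein metrics as envelopes of disc functionals}
\author{Claude}
\date{Autonomous unpublished manuscript}
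\subjclass[2020]{Primary 32U05, 32Q20; secondary 32Q45, 32W20, 53E30}

\begin{document}

\begin{abstract}
We show that K\"ahler--Einstein metrics and the K\"ahler--Ricci flow can be
computed from the Taylor coefficients of analytic discs. The infimum that
defines the envelope of a disc functional is replaced by an iterated integral
over the first $N$ coefficients, with exponents $1,2,\dots,N$. For the zero
functional on an arbitrary compact complex manifold, the resulting volume forms
converge to the singular K\"ahler--Einstein volume form if the manifold is of
general type, and to zero otherwise. The same formula gives the Cheng--Yau
metric of a bounded convex or strongly pseudoconvex domain. For the Nevanlinna
characteristic of a K\"ahler form, the limit is the potential of the
K\"ahler--Ricci flow. The proof rests on a sharp bound for the entropy of a
random analytic disc.
\end{abstract}

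\maketitle

\section*{Introduction}

Poletsky \cite{P} and Bu and Schachermayer \cite{BS} discovered that extremal
plurisubharmonic functions can be written as infima over analytic discs. Rosay
\cite{R} proved the formula for the Poisson functional on all complex manifolds,
and L\'arusson and Sigurdsson \cite{LS} did the same for the Riesz and Lelong
functionals. The theory now covers quasi-plurisubharmonic functions \cite{M} and
singular spaces \cite{DF}. All these envelopes are governed by the
\emph{homogeneous} Monge--Amp\`ere equation. This is to be expected: a disc
tests the Levi form in one direction at a time, so an infimum over discs detects
its least eigenvalue. The canonical metrics of complex geometry are governed by
its determinant.

In this paper we give disc formulas for such metrics. The simplest case is the
following. Let $X$ be a bounded convex or strongly pseudoconvex domain in
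$\C^n$, or a compact Kobayashi hyperbolic manifold of dimension $n$ with ample
canonical bundle. Let $\omega=i\sum g_{j\bar k}\,dz_j\wedge d\bar z_k$ be its
complete K\"ahler metric with $\Ric\omega=-\omega$. In coordinates centred at
$x$, let $I_N(x)\subset(\C^n)^N$ be the set of those $(a_1,\dots,a_N)$ for which
some holomorphic map of the unit disc into $X$ has the expansion
$a_1z+\dots+a_Nz^N+\cdots$. Thus $I_1(x)$ is the closed Kobayashi indicatrix,
and the sets $I_N(x)$ belong to the higher order Kobayashi metrics (see
\cite{BDJ}). Take the $L^N$ norm of the characteristic function of $I_N(x)$ in
$a_N$, then the $L^{N-1}$ norm of the result in $a_{N-1}$, and so on down to the
$L^1$ norm in $a_1$. Call the resulting number $\|I_N(x)\|$. We prove that
\[
\det\big(g_{j\bar k}(x)\big)=\lim_{N\to\infty}
\bigg(\frac{\pi e^{1+\gamma_E/2}}{\sqrt N\,\log N}\bigg)^{n}\,
\|I_N(x)\|^{-1/(1+\frac12+\dots+\frac1N)},
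\]
where $\gamma_E$ is Euler's constant. Since $\omega=\ddb\log\det(g_{j\bar k})$,
this determines the metric.

The same iterated integral turns a disc functional $H$ into a sequence of
envelopes $E_NH$, and the formula above is the case $H=0$. On manifolds that are
not hyperbolic we use the discs with $(1-|z|^2)|f'(z)|\le B$. The limits turn
out to depend neither on $B$ nor on the metric used to measure $f'$. Our main
result, Theorem \ref{main}, compares the envelopes with subsolutions and
supersolutions of the Monge--Amp\`ere equation. It has two principal
consequences. On every compact complex manifold, $\exp E_N0$ converges to the
singular K\"ahler--Einstein volume form if the manifold is of general type, and
to zero if it is not. In particular, analytic discs compute the volume of the
canonical bundle (Theorem \ref{compact}). On every compact K\"ahler manifold,
the envelopes of the Nevanlinna characteristic of a K\"ahler form, a functional
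of Riesz type, converge to the potential of the K\"ahler--Ricci flow (Theorem
\ref{flow}). This also gives a disc formula for Calabi--Yau metrics.

The closest earlier work is of three kinds. First, extremal problems for discs
have recently been used to show that compact hyperbolic K\"ahler manifolds have
ample canonical bundle \cite{O} and to construct rational curves \cite{LSWZ};
see also \cite{QT,Z}. These papers obtain positivity statements and
inequalities, whereas our concern is the exact value of the volume form. Like
them, we deform discs along Wiener--Masani frames, whose determinants bring in
the canonical bundle. Second, Gaveau \cite{G} wrote the Monge--Amp\`ere equation
as a Bellman equation and solved it by controlled diffusions; see \cite{Sr} for
the K\"ahler--Einstein case. Section 4 realizes such a diffusion inside an
analytic disc, in the spirit of \cite{BS}. Third, Tsuji \cite{T} and Berman
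\cite{Be} constructed the K\"ahler--Einstein volume form from pluricanonical
sections. Our formula is a counterpart of theirs in which sections on $X$ are
replaced by maps into $X$.

The main new ingredient is the entropy bound of Section 3, which holds for every
probability distribution on the discs under consideration. Both this bound and
the construction in Section 4 depend on a quantitative tubular neighbourhood of
a disc, which plays the part that the Stein neighbourhood plays in \cite{R,LS}.

We write $\D$ for the unit disc, $\lambda$ for normalized arc length on the unit
circle $\T$, $dV$ for Lebesgue measure, and $\Ex$ for expectation. For a real
$(1,1)$-form $\alpha=i\sum\alpha_{j\bar k}\,dz_j\wedge d\bar z_k$ we set
$\alpha(\xi)=\sum\alpha_{j\bar k}\xi_j\bar\xi_k$ and
$\det\alpha=\det(\alpha_{j\bar k})$. If $\gamma$ is a Hermitian metric, then
$\tr_\gamma\alpha=\sum\gamma^{\bar kj}\alpha_{j\bar k}$, and
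$\theta_\gamma=\ddb\log\det\gamma$ is minus its Ricci form. Manifolds are
connected.

\section{Envelopes of order $N$}

Let $X$ be a complex manifold of dimension $n$ with a Hermitian metric
$\omega_X$ of \emph{bounded geometry}. This means that each $p\in X$ is the
centre of a holomorphic chart $\kappa_p$ onto the unit ball, in which the matrix
of $\omega_X$, its inverse, and their derivatives of each order are bounded
independently of $p$. Every metric on a compact manifold qualifies. A family of
smooth functions or forms is called \emph{bounded} if the derivatives of each
order are uniformly bounded in these charts. For metrics we require this of the
inverses too.

A \emph{weight} $v$ assigns a function to each coordinate system in such a way
that $e^v\,dV$ does not depend on the coordinates. An example is
$\log\det\gamma$. The difference of two weights is a function, and $\ddb v$ is
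globally defined. Plurisubharmonic weights are the same as semipositive singular
metrics on the canonical bundle $K_X$. We call $v$ bounded if
$v-\log\det\omega_X$ is.

For a holomorphic map $f:\D\to X$ and a real $(1,1)$-form $\alpha$, let
\[
T_\alpha(f,r)=\frac1\pi\int_{r\D}\log\frac{r^2}{|z|^2}\;\alpha(f'(z))\,dV(z),
\qquad T_\alpha(f)=T_\alpha(f,1).
\]
The latter is defined if $\alpha\ge0$ or if $f$ extends holomorphically past
$\T$. Jensen's formula reads
\begin{equation}\label{jensen}
T_{\ddb u}(f,r)=\int_\T u(f(rz))\,d\lambda(z)-u(f(0)),
\end{equation}
and $-T_{\ddb u}$ is the Riesz functional of $u$ in \cite{LS}.

Fix $B>0$. Let $\cN_x$ be the compact space of holomorphic maps $f:\D\to X$ with
\[
f(0)=x,\qquad (1-|z|^2)\,|f'(z)|_{\omega_X}\le B\quad\text{on }\D .
\]
If the Kobayashi--Royden metric dominates a multiple of $\omega_X$ and $B$ is
large, then $\cN_x$ contains all discs centred at $x$. Let $a_k(f)\in\C^n$ be
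the Taylor coefficients of $f$ in coordinates centred at $x$, and call
$(a_1(f),\dots,a_N(f))$ the $N$-jet of $f$. For a Borel function $\Phi\ge0$ on
$(\C^n)^N$, put
\[
\|\Phi\|_N=\Big\|\cdots\big\|\,\|\Phi\|_{L^N(a_N)}\big\|_{L^{N-1}(a_{N-1})}
\cdots\Big\|_{L^1(a_1)} .
\]
Throughout the paper,
\[
\eps=\Big(1+\frac12+\dots+\frac1N\Big)^{-1},\qquad w_k=\frac\eps k,\qquad
c_N=n\sum_{k=1}^Nw_k\log(\pi e\,w_k).
\]
Thus $\sum_{k\le N}w_k=1$. Since
$\sum_{k\le N}k^{-1}\log k=\frac12\log^2N+O(1)$, the number $e^{c_N}$ is
asymptotic to the constant factor in the formula of the introduction.

Let $H$ be a disc functional with values in $[0,\infty]$ which is lower
semicontinuous on each $\cN_x$. We need only $H=T_\alpha$ with $\alpha\ge0$,
including $H=0$. Let $H_N(a)$ be the infimum of $H(f)$ over all $f\in\cN_x$ with
$N$-jet $a$, with $\inf\emptyset=\infty$. The \emph{envelope of order $N$} of
$H$ is
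\[
E_NH(x)=c_N-\eps\log\big\|e^{-H_N/\eps}\big\|_N .
\]
With the supremum norm in place of $\|\cdot\|_N$, and without $c_N$, this would
be the usual envelope $\inf_{\cN_x}H$. A change of coordinates with derivative
$J$ at $x$ replaces $a_k$ by $Ja_k$ plus a polynomial in $a_1,\dots,a_{k-1}$, so
it multiplies the norm by $|\det J|^{2/\eps}$. Hence $E_NH$ is a weight. In
proofs we use the chart $\kappa_x$.

A \emph{random disc} is a random element $f$ of $\cN_x$. Let
$h_k=h(a_k\mid a_{<k})\in[-\infty,\infty)$ be the differential entropy of
$a_k(f)$ conditioned on the preceding coefficients, and put
\[
\cS(f)=\sum_{k=1}^Nw_k\big(h_k-n\log(\pi w_k)\big).
\]
We shall use the chain rule for entropy, the fact that conditioning does not
increase entropy, and the Gaussian bound
\begin{equation}\label{gauss}
h(\xi)\le n\log(\pi\beta)+\beta^{-1}\Var\xi,\qquad\beta>0,
\end{equation}
for a random vector $\xi$ in $\C^n$, where $\Var\xi=\Ex|\xi-\Ex\xi|^2$.

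\begin{lemma}\label{gibbs}
We have $E_NH(x)=n+\inf\,\{\Ex H(f)-\cS(f)\}$, where $f$ ranges over all random
discs in $\cN_x$.
\end{lemma}

\begin{proof}
Set $V_N=-H_N$ and $V_{k-1}=w_k\log\int e^{V_k/w_k}\,dV(a_k)$. These functions
are bounded above, and $V_0=\eps\log\|e^{-H_N/\eps}\|_N$. Gibbs' inequality
gives $w_kh_k+\Ex V_k\le\Ex V_{k-1}$ for every random disc. Summing, we get
$\sum w_kh_k-\Ex H(f)\le V_0$. If $V_0>-\infty$, equality holds when $a_k$ has
conditional density $e^{(V_k-V_{k-1})/w_k}$ for each $k$ and $f$ is a measurably
chosen minimizer of $H$ with the resulting jet. Finally,
$c_N=n+n\sum w_k\log(\pi w_k)$.
\end{proof}

For a metric $\gamma$ and a real $(1,1)$-form $\alpha$, consider the weight
\[
\cL(\gamma,\alpha)=\tr_\gamma\alpha-n+\log\det\gamma .
\]
It is convex in $\gamma^{-1}$. Its pointwise infimum over $\gamma$ is
$\log\det\alpha$ where $\alpha>0$, and $-\infty$ elsewhere. We can now state the
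main result.

\begin{comparison}\label{main}
Let $X$ have bounded geometry and let $B>0$.
\begin{enumerate}
\item Let $\gamma$ be a bounded Hermitian metric and $v$ a plurisubharmonic
weight with $\ddb v\ge\gamma$ and $v\le\log\det\gamma$. Then
$\liminf E_N0\ge v$, uniformly on each set where $v-\log\det\omega_X$ is bounded
below.
\item Let $\gamma$ be a bounded Hermitian metric and $v$ a bounded weight with
$\cL(\gamma,\ddb v)\le v$. Then $\limsup E_N0\le v$, uniformly on $X$.
\item Let $\omega_t$, $0\le t\le t_0$, be a bounded family of K\"ahler metrics
with $\partial_t\omega_t=\theta_{\omega_t}$, where $t_0>1$. Then, uniformly on
$X$,
\[
\lim_{N\to\infty}E_NT_{\omega_0}=n+\int_0^1\log\det\omega_t\,dt .
\]
\end{enumerate}
\end{comparison}

The lower bounds are proved in Section 3 and the upper bounds in Section 4.

\section{Tubes around analytic discs}

In this section $\gamma$ belongs to a bounded family of Hermitian metrics and
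$d$ is its distance function. The constants $c,C,A>0$ depend only on $X$,
$\omega_X$, $B$, and the family.

We use a fibrewise holomorphic substitute for the inverse of the exponential
map, as in \cite{D2}. Take a bounded partition of unity $(\chi_i)$ with
uniformly locally finite supports, where $\chi_i$ is supported in
$\{|\kappa_i|<\frac12\}$ for one of our charts $\kappa_i$. For $d(p,q)<c$ put
\[
\Lambda(p,q)=\sum_i\chi_i(p)\,d\kappa_i(p)^{-1}
\big(\kappa_i(q)-\kappa_i(p)\big)\in T_pX .
\]
Then $\Lambda(p,\cdot)$ is a holomorphic chart centred at $p$ whose derivative
at $p$ is the identity. The expressions multiplying the $\chi_i$ are holomorphic
in $(p,q)$ and agree to first order on the diagonal. Hence
$\bar\partial_p\Lambda(p,q)=Q(p,\Lambda(p,q))$, where $Q(p,V)$ is holomorphic in
$V$ and $|Q(p,V)|\le C|V|^2$. It follows that if $f$ is a holomorphic disc, a
nearby map $g$ is holomorphic if and only if the section $V=\Lambda(f,g)$ of
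$f^*TX$ satisfies
\begin{equation}\label{cr}
\partial V/\partial\bar z=Q(f,V)\,\overline{f'} .
\end{equation}

In the next three lemmas, $F\in\cN_x$, $0<r<1$, and
\[
f(z)=F(rz),\qquad y=1-r^2,\qquad P(z)=1+(1-|z|^2)/y .
\]
The function $U(z)=\log\big((1-r^2|z|^2)/y\big)$ vanishes on $\T$ and satisfies
\begin{equation}\label{U}
U\le\log P,\qquad |f'|^2\le-C\,U_{z\bar z},\qquad |f'|\le C/y .
\end{equation}

By the Wiener--Masani theorem \cite{WM} (see also \cite{BR}), a smooth positive
definite matrix function on $\T$ can be written as $O^*O$, where $O$ is
continuous and invertible on $\overline\D$ and holomorphic in $\D$. Thus $f^*TX$
has a frame $S(z):\C^n\to T_{f(z)}X$, holomorphic in $\D$ and continuous on
$\overline\D$, which is $\gamma$-unitary on $\T$. It is unique if we require the
matrix $S(0)$ to be positive definite.

\begin{lemma}\label{frame}
We have $\|S\|\le P^A$, $\|S^{-1}\|\le P^A$, and
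\[
\log|\det S(0)|^2=-\log\det\gamma(x)-T_{\theta_\gamma}(f).
\]
\end{lemma}

\begin{proof}
The curvature of $\gamma$ is bounded, so by \eqref{U} the function
$\log|Su|_\gamma-AU$ is subharmonic for every unit vector $u$, if $A$ is large.
It vanishes on $\T$, so it is nonpositive. The same argument applies to the dual
frame. The logarithm of the Gram determinant of $S$ is a potential of
$f^*\theta_\gamma$ which vanishes on $\T$, and Jensen's formula gives the
identity.
\end{proof}

\begin{lemma}\label{tube}
Let $M\ge1$ be an integer, $\eta=\min\{1,My\}$, and $\delta=c\,\eta^{3A+3}$ with
$c$ small. There is a continuous map
$\Psi:\overline\D\times\{u\in\C^n:|u|<\delta\}\to X$, holomorphic in the
interior, such that
\[
\Lambda\big(f(z),\Psi(z,u)\big)=z^MS(z)\big(u+\sigma(z,u)\big),\qquad
|\sigma(z,u)|\le|u|^2/\delta,
\]
where $\sigma$ is continuous and is holomorphic in $u$. If
$\xi(z)=\sum_{i\ge1}\xi_iz^i$ is holomorphic on $\D$ and $|\xi|<\delta$, then
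$g(z)=\Psi(z,\xi(z))$ has the same $M$-jet as $f$, and
\begin{equation}\label{triang}
a_{M+i}(g)=S(0)\,\xi_i+p_i(\xi_1,\dots,\xi_{i-1}),\qquad i\ge1,
\end{equation}
with polynomials $p_i$ that depend only on $\Psi$.
\end{lemma}

\begin{proof}
Since $|z|^M\le e^{-\eta(P-1)/2}$, we have
\begin{equation}\label{pinch}
|z|^MP^a\le C_a\,\eta^{-a},\qquad a>0 .
\end{equation}
By \eqref{cr} we must solve $\partial\sigma/\partial\bar z=R(z,u+\sigma)$, where
$R(z,u)=z^{-M}S^{-1}Q(f,z^MSu)\overline{f'}$. By Lemma \ref{frame}, \eqref{U},
and \eqref{pinch}, $R$ is defined and holomorphic in $u$ for $|u|<4\delta$, and
\[
|R(z,u)|\le C|z|^MP^{3A}y^{-1}|u|^2\le Cc\,y^{-1}P^{-3}\,|u|^2/\delta .
\]
We invert $\partial/\partial\bar z$ by a weighted Cauchy transform of the type
in \cite{BA},
\[
\cK\varphi(z)=\frac1\pi\int_\D\frac{\varphi(\zeta)}{z-\zeta}\;
\frac{y+1-|\zeta|^2}{y+1-\bar\zeta z}\,dV(\zeta).
\]
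The last factor is holomorphic in $z$, equals $1$ at $z=\zeta$, and has modulus
at most $2yP(\zeta)/(y+|z-\zeta|)$. So if $|\varphi|\le y^{-1}P^{-3}$, then
\[
|\cK\varphi(z)|\le\int_\D
\frac{P(\zeta)^{-2}\,dV(\zeta)}{|z-\zeta|\,(y+|z-\zeta|)}\le C .
\]
Indeed, the region $|z-\zeta|\le y$ contributes at most $2\pi$. The integral of
$P^{-2}$ over a disc of radius $2^{j+1}y$ is at most $C2^jy^2$, so the region
$2^jy<|z-\zeta|\le2^{j+1}y$ contributes at most $C2^{-j}$.

With Cauchy's estimates for $R$, this shows that for small $c$ the map
$\sigma\mapsto\cK R(\cdot,u+\sigma)$ is a contraction of the ball of radius
$|u|$ in $C(\overline\D,\C^n)$, with values of norm at most $|u|^2/\delta$. The
iterates starting at $0$ are holomorphic in $u$, and hence so is the fixed
point. This defines $\Psi$.

Near $(0,0)$, in our chart, $\Psi(z,u)-f(z)$ is $z^M$ times a holomorphic map
which vanishes for $u=0$ and has $u$-derivative $S(z)$ there. Substituting
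$u=\xi(z)$ gives the last assertion.
\end{proof}

Next comes a Schwarz lemma for pairs of discs. We take $A$ large enough for both
it and Lemma \ref{frame}.

\begin{lemma}\label{schwarz}
Let $F,G\in\cN_x$ have the same $m$-jet, $m\ge1$, and put
$\varphi=\min\{d(F,G),1\}$. Then
\begin{equation}\label{sch1}
\varphi(rz)\le C\,|z|^{m+1}P(z)^A\max_{r\T}\varphi,\qquad z\in\overline\D .
\end{equation}
Moreover,
\begin{equation}\label{sch2}
\varphi(z)\le Ce^{-m(1-|z|^2)/4},\qquad |a_{m+1}(F)-a_{m+1}(G)|\le Cm^A .
\end{equation}
\end{lemma}

\begin{proof}
In a chart, $|\Lambda(p,q)|$ is the norm of the holomorphic vector $q-p$ with
respect to a Hermitian matrix that depends smoothly on $(p,q)$, with uniform
bounds. Flattening it to a constant away from the diagonal, we get a function
$\varrho$ on $X\times X$, comparable to $\min\{d,1\}$, such that
$\ddb\log\varrho$ is bounded below. By \eqref{U}, the function
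$\log\varrho(F(rz),G(rz))-AU(z)-(m+1)\log|z|$ is subharmonic, which gives
\eqref{sch1}. Both estimates in \eqref{sch2} follow by taking $y=1/(m+1)$, the
first being trivial for $|z|\ge r$.
\end{proof}

For $0<r<s<1$, let $\Pi$ be the law of the pair $(\zeta,z)$, where $\zeta$ is
uniform on $r\T$ and $z\in s\T$ is distributed by the harmonic measure of $s\D$
at $\zeta$. Note that $z$ is uniform on $s\T$.

\begin{lemma}\label{incr}
If $F\in\cN_x$ and $0<\rho<c$, then
\[
\int\min\{d(F(z),F(\zeta)),\rho\}^2\,d\Pi\le
(1+C\rho)\big(T_\gamma(F,s)-T_\gamma(F,r)\big).
\]
\end{lemma}

\begin{proof}
Let $\kappa$ be the chart at $F(\zeta)$, modified linearly so that $\gamma$ is
Euclidean at the centre. Extend $\psi=\min\{|\kappa|^2,\rho^2\}$ to $X$ by the
constant $\rho^2$. Then $\min\{d(\cdot,F(\zeta)),\rho\}^2\le(1+C\rho)\psi$. If
$u_{z\bar z}=\gamma(F')$ on $\D$, then $\psi\circ F-(1+C\rho)u$ is
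superharmonic. Apply the super-mean value inequality at $\zeta$, where
$\psi\circ F$ vanishes, and average over $\zeta$.
\end{proof}

\section{The entropy of a random disc}

We bound $\cS$ from above by cutting the coefficients into overlapping windows.
Fix an integer $D\ge1$ and put
\[
\ell=2\lceil\log^2(1/\eps)\rceil,\qquad r_j^2=1-\ell^{-j}.
\]
Every power of $\ell$ is $\eps^{-o(1)}$, and $e^{-\ell/4}=o(\eps^2)$. Define $J$
by $\ell^J<N\le\ell^{J+1}$. For $2\le j\le J$ let
\[
K_j=\{k\le N:\ell^j<k\le\ell^{j+D}\},\qquad W_j=\sum_{k\in K_j}w_k,\qquad
\cS_j=\sum_{k\in K_j}w_k\big(h_k-n\log(\pi w_k)\big).
\]
In this section constants may depend on $D$. The symbol $o(\cdot)$ refers to
$N\to\infty$ and is uniform in all other data, including $x$, $j$, and the
random disc.

\begin{proposition}\label{window}
Let $F$ be a random disc in $\cN_x$, let $\gamma$ belong to a bounded family of
Hermitian metrics, and let $0<b\le1$. Put $r=r_{j-1}$, $s=r_{j+D+1}$, and
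$\Delta=\Ex\,[T_\gamma(F,s)-T_\gamma(F,r)]$. Then
\[
\cS_j\le\big((1+o(1))\,b+\eps^{2/3}\big)\Delta
-W_j\big(n\log b+\log\det\gamma(x)+\Ex\,T_{\theta_\gamma}(F,s)\big)+o(\eps).
\]
\end{proposition}

\begin{proof}
The idea is that the low coefficients, together with a small amount of extra
information, confine $F$ to a single tube, and inside the tube we can use
Parseval's formula. Set $m=\ell^j$ and $M=m/2$. We shall apply Lemma \ref{tube}
at the radius $s$, so that $\eta=\ell^{-D-1}/2$ and $\delta=c\,\eta^{3A+3}$. Put
$\rho=\eta^{2A}\delta/\ell$. Then $\rho\ge\ell^{-C}$, so $\eps^2=o(\rho)$. By
\eqref{sch2}, for large $N$,
\begin{equation}\label{inner}
d(F,G)\le\eps^2\ \text{ on }r\T
\quad\text{whenever $F,G\in\cN_x$ have the same $m$-jet.}
\end{equation}

\emph{Step 1: the extra information.} Divide $s\T$ into
$\nu\le C\ell^{D+1}m/\rho$ equal arcs $\Gamma_i$, on each of which every disc in
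$\cN_x$ varies by at most $\rho/20$. Let $z_i$ be the midpoint of $\Gamma_i$ and
$\zeta_i=rz_i/s$. Using a maximal $\rho/4$-separated set, partition $X$ into
Borel pieces of diameter at most $\rho/2$. By bounded geometry, a ball of radius
$R$ meets at most $Ce^{CR}\rho^{-2n}$ pieces. Let $Y_i=0$ if
$d(F(z_i),F(\zeta_i))\le\rho/4$, and otherwise let $Y_i$ be the piece containing
$F(z_i)$. Put $Y=(Y_1,\dots,Y_\nu)$.

Call the set of discs with a given $m$-jet and a given $Y$ a \emph{cell}. By
\eqref{inner}, two discs in one cell are within $\rho/2+\eps^2$ of each other at
each $z_i$, and hence within $\rho$ on $s\T$.

We claim that the Shannon entropy of $Y$ given the $m$-jet satisfies
\begin{equation}\label{info}
\Ent(Y\mid a_{\le m})\le m\,\ell^C\sqrt\Delta .
\end{equation}
Let $\Gamma_i'\subset r\T$ be an arc about $\zeta_i$ of length $c\rho(1-r^2)$,
on which every disc in $\cN_x$ varies by at most $\rho/20$. The sets
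$\Gamma_i'\times\Gamma_i$ are disjoint. The Poisson kernel is at least
$c/(1-r^2)$ on them, so each has $\Pi$-measure at least $c\rho/\nu$. If
$Y_i\ne0$, then $d(F(z),F(\zeta))\ge\rho/8$ on the $i$th set. Writing $q_i$ for
the probability that $Y_i\neq0$, we get from Lemma \ref{incr} that
\[
\frac1\nu\sum_iq_i\le C\rho^{-3}\Delta .
\]
The $m$-jet determines $F(\zeta_i)$ up to $\eps^2$, and
$d(F(z_i),F(\zeta_i))\le C\log\ell$. So once the jet is given, $Y_i$ takes at
most $\ell^C$ values. A variable with that many values which is nonzero with
probability $q$ has entropy at most $C\sqrt q\log\ell$. Subadditivity of entropy
and concavity of the square root now give \eqref{info}.

\emph{Step 2: a cell lies in a tube.} Fix a cell and a disc $F_0$ in it. Let $S$
and $\Psi$ be the frame and the tube of $f(z)=F_0(sz)$. For $F$ in the cell,
\eqref{sch1} gives
\[
d(F(sz),f(z))\le C\rho\,|z|^{2M+1}P^A,
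\]
since the right-hand side is $o(1)$ by \eqref{pinch}. Using Lemma \ref{frame}
and \eqref{pinch} again, we see that $V(z)=z^{-M}S(z)^{-1}\Lambda(f(z),F(sz))$
satisfies $|V(z)|\le C|z|\,\delta/\ell$. For $|u|=O(\delta/\ell)$, Cauchy's
estimates give $d_u\sigma=O(1/\ell)$. Hence the equation $u+\sigma(z,u)=V(z)$
has a unique small solution $u=\xi(z)$, and
\[
F(sz)=\Psi(z,\xi(z)),\qquad\xi(0)=0 .
\]
The map $\xi$ is continuous on $\overline\D$. It is holomorphic in
$\D\setminus\{0\}$ by the implicit function theorem, and therefore in $\D$.

For $z\in\T$ the map $z^MS(z)$ is unitary. So the inverse $\iota_z$ of
$\Psi(z,\cdot)$ is defined and $(1+o(1))$-Lipschitz on the ball of radius
$4\rho$ about $f(z)$, and $\xi(z)=\iota_z(F(sz))$.

\emph{Step 3: variance in a cell.} Let a prime denote conditioning on the cell,
with $F_0$ held fixed. We claim that for all $z\in\T$ and $\zeta\in r\T$,
\begin{equation}\label{var}
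\Var'\xi(z)\le(1+o(1))\,\Ex'\min\{d(F(sz),F(\zeta)),4\rho\}^2+\eps^2 .
\end{equation}
Let $p=F_0(\zeta)$. By \eqref{inner}, $d(F(\zeta),p)\le\eps^2$ throughout the
cell. If $d(p,f(z))\ge3\rho$, the minimum in \eqref{var} is at least $\rho$,
while $|\xi(z)|\le(1+o(1))\rho$, and \eqref{var} follows. Otherwise
$d(F(sz),p)\le4\rho$, and we use
\begin{gather*}
\Var'\xi(z)\le\Ex'|\xi(z)-\iota_z(p)|^2\le(1+o(1))\,\Ex'd(F(sz),p)^2,\\
d(F(sz),p)\le\min\{d(F(sz),F(\zeta)),4\rho\}+\eps^2 .
\end{gather*}
This proves the claim. Integrating it against $\Pi$ and applying Parseval's
formula and Lemma \ref{incr}, we obtain
\begin{equation}\label{pars}
\sum_{i\ge1}\Var'\xi_i\le
(1+o(1))\,\Ex'[T_\gamma(F,s)-T_\gamma(F,r)]+\eps^2 .
\end{equation}

\emph{Step 4: entropy.} By \eqref{triang}, the vectors $s^ka_k(F)$, $k>M$, are
obtained from the $\xi_{k-M}$ by an invertible triangular substitution with
diagonal $S(0)$. So for $k\in K_j$,
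\[
h'(a_k\mid a_{<k})\le h'(\xi_{k-M})+\log|\det S(0)|^2-2nk\log s,
\]
and $-2k\log s\le2/\ell$. Apply \eqref{gauss} with $\beta=w_k/b$, multiply by
$w_k$, and sum. By Lemma \ref{frame},
\begin{multline*}
\sum_{k\in K_j}w_k\big(h'(a_k\mid a_{<k})-n\log(\pi w_k)\big)\\
\le b\sum_i\Var'\xi_i
-W_j\big(n\log b+\log\det\gamma(x)+T_{\theta_\gamma}(F_0,s)-2n/\ell\big).
\end{multline*}
After we insert \eqref{pars}, the only term that depends on $F_0$ is
$T_{\theta_\gamma}(F_0,s)$. The inequality holds for every $F_0$ in the cell, so
this term may be replaced by $\Ex'T_{\theta_\gamma}(F,s)$. We then average over
the cells. Since $W_j/\ell=o(\eps)$, this gives the asserted bound without the
term $\eps^{2/3}\Delta$, but with $h(a_k\mid a_{<k},Y)$ in place of $h_k$.

Now $h_k$ exceeds $h(a_k\mid a_{<k},Y)$ by the mutual information of $a_k$ and
$Y$ given $a_{<k}$. These quantities are nonnegative, and their sum over $k>m$
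is at most $\Ent(Y\mid a_{\le m})$. As $w_k\le\eps/m$ on $K_j$, the total
correction is by \eqref{info} at most
\[
\eps\,\ell^C\sqrt\Delta\le\eps^{2/3}\Delta+\eps^{4/3}\ell^{2C}
=\eps^{2/3}\Delta+o(\eps).\qedhere
\]
\end{proof}

Before summing over the windows we record some bookkeeping. Each $k$ with
$\ell^{D+1}<k\le N$ lies in exactly $D$ windows, and each smaller $k$ in at most
$D$. By \eqref{sch2} we have $h_k\le C\log(2k)$, and
$\sum_{k\le\ell^{D+1}}w_k\log(2k/\eps)=o(1)$. Hence
\begin{equation}\label{sum}
D\,\cS(F)\le\sum_j\cS_j+o(1),\qquad\sum_jW_j=D+o(1).
\end{equation}
Also $W_j=(1+o(1))D\eps\log\ell$ for $j\le J-D$, and $W_i\le(1+o(1))W_j$
whenever $i\ge j$. We put $W_j=0$ for $j>J$. Since $J\sim1/(\eps\log\ell)$, the
terms $o(\eps)$ in Proposition \ref{window} add up to $o(1)$.

\begin{proof}[Proof of Theorem \ref{main}(1)]
Let $v(x)>-\infty$ and let $F$ be a random disc in $\cN_x$. The function
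$u=v-\log\det\gamma$ is nonpositive and $\ddb u\ge\gamma-\theta_\gamma$, so
Jensen's formula gives
\[
\log\det\gamma(x)+T_{\theta_\gamma}(F,s)\ge v(x)+T_\gamma(F,s).
\]
Put
\[
\varphi_i=\Ex\,T_\gamma(F,r_i),\qquad
\Delta_j=\varphi_{j+D+1}-\varphi_{j-1},\qquad
Z=\sum_jW_j\varphi_{j+D+1},\qquad b_j=\frac1{D+3}\sum_{i\ge j}W_i .
\]
Proposition \ref{window} with $b=b_j$ and \eqref{sum} yield
\begin{equation}\label{tot}
D\,\cS(F)\le(1+o(1))\sum_jb_j\Delta_j+\eps^{2/3}\sum_j\Delta_j-Z
-\sum_jW_j\big(n\log b_j+v(x)\big)+o(1).
\end{equation}
We show that $Z$ absorbs the first two terms. Summation by parts gives
\[
\sum_jb_j\Delta_j\le\sum_j(b_j-b_{j+D+2})\,\varphi_{j+D+1}
\le\Big(\frac{D+2}{D+3}+o(1)\Big)Z .
\]
Next, $\sum\Delta_j\le(D+2)\varphi_{J+D+1}$, and the bound on $F'$ gives
$\varphi_{i+1}-\varphi_i\le C\log\ell$. Let $p=\lceil\eps^{-1/2}\rceil$. Keeping
only the terms of $Z$ with $J-2p<j\le J-p$, for which $W_j\ge\eps$, we get
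$Z\ge p\,\eps\,(\varphi_{J+D+1}-Cp\log\ell)$. Therefore
\[
\eps^{2/3}\sum_j\Delta_j\le C\eps^{1/6}(Z+\log\ell)=o(1)\,(1+Z).
\]
Finally,
\[
\sum_jW_j\log b_j\ge(D+3)\int_0^{b_2}\log t\,dt
=D\Big(\log\frac D{D+3}-1\Big)+o(1).
\]
Since $Z\ge0$, it follows from \eqref{tot} that
\[
\cS(F)\le n-v(x)+n\log(1+3/D)+o(1)\,(1+|v(x)|).
\]
Apply Lemma \ref{gibbs}, and let $N\to\infty$ and then $D\to\infty$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{main}(3)]
Let $F$ be a random disc with $\Theta=\Ex\,T_{\omega_0}(F)<\infty$. Put
$\varphi_i(t)=\Ex\,T_{\omega_t}(F,r_i)$. Then
$\varphi_i'(t)=\Ex\,T_{\theta_{\omega_t}}(F,r_i)$ and
$|\varphi_i'|+|\varphi_i''|\le C\Theta$. Apply Proposition \ref{window} with
\[
b=1,\qquad\gamma=\omega_{t_j},\qquad t_j=\frac1{D+2}\sum_{i\ge j}W_i,
\]
so that $\Delta$ is $\Delta_j=\varphi_{j+D+1}(t_j)-\varphi_{j-1}(t_j)$. We have
$\varphi_i(0)\le\Theta$ and $\sum_j|t_j-t_{j+D+2}-W_j|=o(1)$. Summation by parts
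and Taylor's formula give
\begin{align*}
\sum_j\Delta_j&\le(D+2)\Theta
+\sum_j\big(\varphi_{j+D+1}(t_j)-\varphi_{j+D+1}(t_{j+D+2})\big)\\
&\le(D+2+o(1))\,\Theta+\sum_jW_j\,\varphi_{j+D+1}'(t_j).
\end{align*}
The last sum is $O(\Theta)$, and it cancels the terms
$\Ex\,T_{\theta_\gamma}(F,s)$ in the proposition. By \eqref{sum},
\[
\cS(F)\le\Big(\frac{D+2}D+o(1)\Big)\Ex\,T_{\omega_0}(F)
-\int_0^1\log\det\omega_{Dt/(D+2)}(x)\,dt+o(1).
\]
This uses the flow only on $[0,1]$. For large $D$ we may therefore apply it to
the flow $a\,\omega_{t/a}$ with $a=D/(D+3)$. The coefficient of
$\Ex\,T_{\omega_0}(F)$ is then less than $1$ for large $N$, so
\[
\Ex\,T_{\omega_0}(F)-\cS(F)\ge
n\log a+\int_0^1\log\det\omega_{(D+3)t/(D+2)}(x)\,dt-o(1).
\]
We conclude by Lemma \ref{gibbs}, letting $N\to\infty$ and then $D\to\infty$.
\end{proof}

\section{Random discs of large entropy}

We now show that the bounds of Section 3 are attained. Our building block is a
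bounded random function whose coefficients have nearly Gaussian entropy. It
comes from Schur's algorithm \cite{Sc}.

\begin{lemma}\label{schur}
Let $\tau_1,\dots,\tau_p>0$ have sum $\tau\le\frac12$. There is a random
holomorphic map $g=\sum_{i\ge1}g_iz^i:\D\to\D$, whose law is invariant under
rotations of the source and of the target, such that for $i\le p$ and $z\in\D$,
\[
h(g_i\mid g_{<i})\ge\log(\pi e\tau_i)-2\tau,\qquad
e^{-2\tau}\sum_{i\le p}\tau_i|z|^{2i}\le\Ex|g(z)|^2\le\tau,\qquad
\Ex|g(z)|^4\le C\tau^2 .
\]
\end{lemma}

\begin{proof}
Let $s_1,\dots,s_p\in\D$ be independent, with densities
$(\pi\tau_i)^{-1}(1-|s|^2)^{1/\tau_i-1}$. Then $-\log(1-|s_i|^2)$ is
exponentially distributed with mean $\tau_i$, and
$h(s_i)=\log(\pi e\tau_i)-\tau_i$. With
$\phi_s(\zeta)=(s+\zeta)/(1+\bar s\zeta)$, put
\[
g(z)=z\phi_{s_1}\big(z\phi_{s_2}(\cdots z\phi_{s_p}(0)\cdots)\big).
\]
Rotating the source or the target amounts to rotating the $s_i$, which gives the
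invariance. The coefficient $g_i$ equals $s_i\prod_{l<i}(1-|s_l|^2)$ plus a
function of $s_1,\dots,s_{i-1}$. Hence
$h(g_i\mid g_{<i})=h(s_i)-2\sum_{l<i}\tau_l$, which proves the entropy bound. By
\eqref{gauss} it implies $\Ex|g_i|^2\ge e^{-2\tau}\tau_i$, and so the lower
bound for $\Ex|g(z)|^2$.

By subharmonicity it suffices to prove the upper bounds for $z\in\T$. Put
$u(\zeta)=-\log(1-|\zeta|^2)$ and $q(\zeta)=(1+|\zeta|^2)/(1-|\zeta|^2)$. The
identity $1-|\phi_s(\zeta)|^2=(1-|s|^2)(1-|\zeta|^2)|1+\bar s\zeta|^{-2}$ shows
that the averages of $u(\phi_s(\zeta))$ and $q(\phi_s(\zeta))$ over the argument
of $s$ are $u(s)+u(\zeta)$ and $q(s)q(\zeta)$. Thus
\[
\Ex\,u(g(z))=\tau,\qquad
\Ex\,q(g(z))=\prod_i\frac{1+\tau_i}{1-\tau_i}=1+2\tau+O(\tau^2).
\]
It remains to note that $|\zeta|^2\le u(\zeta)$ and
$|\zeta|^4\le q(\zeta)-1-2u(\zeta)$.
\end{proof}

\begin{proposition}\label{build}
For $0\le t\le1$, let $\gamma_t$ be a bounded family of Hermitian metrics, and
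let $\psi_t$ be a bounded family of weights such that the functions
$\partial_t\psi_t$ form a bounded family. Let $\alpha_0\ge0$ be a bounded closed
$(1,1)$-form, and put $\alpha_t=\alpha_0+\int_0^t\ddb\psi_s\,ds$. If
$\cL(\gamma_t,\alpha_t)\le\psi_t$ for all $t$, then, uniformly on $X$,
\[
\limsup_{N\to\infty}E_NT_{\alpha_0}\le n+\int_0^1\psi_t\,dt .
\]
\end{proposition}

\begin{proof}
We first fix a small $\delta_0>0$, then a large integer $\nu$, and then let
$N\to\infty$. The constants in $O(\cdot)$ may depend on $\delta_0$ but not on
$\nu$. Put
\[
N_0=0,\qquad N_j=\lfloor N^{j/\nu}\rfloor,\qquad r_j^2=1-1/N_j
\qquad(1\le j\le\nu).
\]
The sum of the $w_k$ over $N_j<k\le N_{j+1}$ is $1/\nu+o(1)$. Let
$t_j=1-j/\nu$.

\emph{Step 1: the discs.} Let $f_0$ be the constant disc at $x$. Suppose that we
have constructed a random disc $f_j(z)=F_j(r_jz)$ with $F_j\in\cN_x$. Let $S$
and $\Psi$ be its frame and tube for the metric $\gamma=\gamma_{t_{j+1}}$ and
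$M=N_j$. Here $\eta=1$, so the tube has a fixed radius. Being uniquely
determined by their constructions, $S$ and $\Psi$ depend measurably on $f_j$.
For $j=0$ we take $S$ constant and unitary and define $\Psi$ by
$\Lambda(x,\Psi(z,u))=Su$. The conclusions of Lemmas \ref{frame} and \ref{tube}
then hold with $M=0$ and $P=1$.

Let $g^1,\dots,g^n$ be copies of the function in Lemma \ref{schur}, independent
of each other and of $f_j$, with $\tau_i=w_{M+i}/\delta_0^2$ for
$1\le i\le N_{j+1}-M$. Put
\[
\xi=\delta_0\,(g^1,\dots,g^n),\qquad F_{j+1}(z)=\Psi(z,\xi(z)),\qquad
f_{j+1}(z)=F_{j+1}(r_{j+1}z).
\]

We must check that $F_{j+1}\in\cN_x$. Write $\beta=1-|z|^2$. We have
\[
d\big(f_j(z),F_{j+1}(z)\big)\le C\delta_0|z|^MP^A\le C\delta_0e^{-N_j\beta/4}.
\]
Since $f_j\in\cN_x$, both maps send the disc of radius $c\beta$ about $z$ into
one chart, and Cauchy's estimates give
\[
|F_{j+1}'(z)|_{\omega_X}\le|f_j'(z)|_{\omega_X}
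+C\delta_0\,\beta^{-1}e^{-N_j\beta/8}.
\]
As $1-|r_{j+1}z|^2\ge\max\{\beta,1/N_{j+1}\}$, induction on $j$ yields, with the
same $C$,
\[
|f_{j+1}'(z)|_{\omega_X}\le C\delta_0\sum_{i\le j}
\frac{e^{-N_i\beta/8}}{\max\{\beta,1/N_{i+1}\}} .
\]
For large $N$ we have $N_{i+1}\ge2N_i$, so
$\sum_ie^{-N_i\beta/8}\min\{1,N_{i+1}\beta\}$ is bounded by an absolute
constant. Hence $\beta|F_{j+1}'(z)|_{\omega_X}\le C'\delta_0$, with $C'$
independent of $j$, $\nu$, and $\delta_0$. We choose $\delta_0$ so that
$C'\delta_0\le B$ and so that $\xi$ stays within half the radius of the tube.

\emph{Step 2: the characteristic.} Let $\alpha$ belong to a bounded family of
closed real $(1,1)$-forms. We claim that
\begin{equation}\label{step}
\Ex\,T_\alpha(f_{j+1})=\Ex\,T_\alpha(f_j)
+\frac1\nu\,\Ex\int_\T(\tr_\gamma\alpha)\circ f_j\,d\lambda
+O(\nu^{-3/2})+o(1).
\end{equation}
Write $r=r_{j+1}$ and $G(z,\zeta)=\Psi(z,\zeta\xi(z))$. The form $G^*\alpha$ has
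a potential near $r\overline\D\times\overline\D$, and $G(0,\cdot)$ is constant.
Jensen's formula in each variable gives
\[
\int_\T T_\alpha(G(\cdot,\zeta),r)\,d\lambda(\zeta)
=T_\alpha(f_j,r)+\int_\T T_\alpha(G(rz,\cdot))\,d\lambda(z).
\]
By rotation invariance, the left-hand side has expectation
$\Ex\,T_\alpha(f_{j+1})$. The area of $f_j$ is $O(N_j)$, so
$T_\alpha(f_j,r)=T_\alpha(f_j)+O(N_j/N_{j+1})$. For $|z|=r$,
\[
T_\alpha(G(z,\cdot))=\alpha\big(z^MS(z)\xi(z)\big)+O(|\xi(z)|^3).
\]
On this circle $|z|^M$ and $P$ are $1+o(1)$, so by Lemma \ref{frame} the map
$z^MS(z)$ is within $o(1)$ of a $\gamma$-unitary one. By Lemma \ref{schur}, the
components of $\xi(z)$ are independent, with mean zero and common variance
$1/\nu+O(\nu^{-2})+o(1)$, and $\Ex|\xi(z)|^3=O(\nu^{-3/2})$. Here we have used
that $\sum_iw_{M+i}(1-r^{2i})\le\eps$. This proves \eqref{step}. Summing it over
$j$ shows also that
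\begin{equation}\label{bdd}
\Ex\,T_\alpha(f_j)=O(1).
\end{equation}

\emph{Step 3: the entropy.} Let $f=f_\nu$, and let $\cS^{(j)}$ be the part of
$\cS(f)$ with $N_j<k\le N_{j+1}$. For these $k$, later steps only dilate the
coefficient:
\[
a_k(f)=a_k(F_{j+1})\prod_{i>j}r_i^k .
\]
The dilations change $\cS^{(j)}$ by $O(\nu\eps)=o(1)$. The coefficients
$a_{<k}(f)$ are functions of $f_j$ and $\xi_1,\dots,\xi_{k-M-1}$, and
conditioning on all of these does not increase $h_k$. By \eqref{triang}, Lemmas
\ref{frame} and \ref{schur}, and \eqref{bdd},
\begin{equation}\label{entlow}
\cS^{(j)}\ge\frac1\nu\big(n-\log\det\gamma(x)-\Ex\,T_{\theta_\gamma}(f_j)\big)
-O(\nu^{-2})-o(1).
\end{equation}

\emph{Step 4: summation.} Put $\varphi_j=\Ex\,T_{\alpha_{t_j}}(f_j)$, and write
$\alpha=\alpha_{t_{j+1}}$ and $\psi=\psi_{t_{j+1}}$. The closed forms
$\nu^2(\alpha_{t_j}-\alpha-\nu^{-1}\ddb\psi)$ lie in a bounded family. So
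\eqref{step} and \eqref{bdd} give
\[
\varphi_{j+1}-\varphi_j=\frac1\nu\,\Ex\Big[\int_\T(\tr_\gamma\alpha)\circ f_j\,
d\lambda-T_{\ddb\psi}(f_j)\Big]+O(\nu^{-3/2})+o(1).
\]
Subtract \eqref{entlow} and apply \eqref{jensen} to the function
$\psi-\log\det\gamma$. The result is
\[
\varphi_{j+1}-\varphi_j-\cS^{(j)}\le\frac1\nu\Big(\psi(x)
+\Ex\int_\T\big(\cL(\gamma,\alpha)-\psi\big)\circ f_j\,d\lambda\Big)
+O(\nu^{-3/2})+o(1).
\]
The integrand is nonpositive by hypothesis. Since $\varphi_0=0$, summing over
$j$ gives
\[
\Ex\,T_{\alpha_0}(f)-\cS(f)\le\int_0^1\psi_t(x)\,dt+O(\nu^{-1/2})+o(1).
\]
Lemma \ref{gibbs} completes the proof.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
For the upper bound in (3), take $\gamma_t=\alpha_t=\omega_t$ and
$\psi_t=\log\det\omega_t$ in Proposition \ref{build}. For (2), let $a>0$ and
$C_0=\sup|\tr_\gamma\ddb v|$, and take
\[
\alpha_0=0,\qquad\gamma_t=(t+a)\gamma,\qquad
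\psi_t=v+n\log(t+a)+\frac{C_0\,a}{t+a}.
\]
Then $\alpha_t=t\,\ddb v$ and $\cL(\gamma_t,\alpha_t)\le\psi_t$. As $a\to0$, the
weight $n+\int_0^1\psi_t\,dt$ tends uniformly to $v$.
\end{proof}

\section{The K\"ahler--Einstein volume form as an envelope}

Let $I_N(x)$ be the set of $N$-jets of discs in $\cN_x$, and put
\[
\mu_N(x)=\exp E_N0(x)=e^{c_N}\,\|1_{I_N(x)}\|_N^{-\eps}.
\]

\begin{theorem}\label{ke}
Let $\omega_X$ be a K\"ahler metric of bounded geometry with
$\Ric\omega_X=-\omega_X$. Then for every $B>0$, the ratio $\mu_N/\det\omega_X$
tends to $1$ uniformly on $X$.
\end{theorem}

\begin{proof}
Parts (1) and (2) of Theorem \ref{main} both apply to $\gamma=\omega_X$ and
$v=\log\det\omega_X$.
\end{proof}

If $X$ is compact and hyperbolic, then $\cN_x$ contains all discs centred at $x$
once $B$ is large. The same is true of a bounded domain with the uniform
squeezing property, because its Cheng--Yau metric has bounded geometry and is
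quasi-isometric to the Kobayashi--Royden metric \cite[Theorem 2]{Y}. This class
includes Teichm\"uller spaces \cite{Y}, bounded convex domains \cite{KZ}, and
bounded strongly pseudoconvex domains \cite{DGZ}. The formula in the
introduction follows.

As a check on the constants, let $X=\D$ and $x=0$. In the Schur parameters the
iterated integral can be evaluated exactly, and
\[
E_N0(0)=1+\sum_{k\le N}w_k\log\Big(w_k+2\sum_{k<l\le N}w_l\Big)
\longrightarrow1+\int_0^1\log(2t)\,dt=\log2 .
\]
This agrees with $\det\omega_X=2(1-|z|^2)^{-2}$.

We turn to arbitrary compact manifolds. Suppose first that $X$ is of general
type, that is, $K_X$ is big. Then there are a plurisubharmonic weight $\vke$ and
a dense Zariski open set $\Omega\subset X$ with the following properties.
\begin{enumerate}
\item[(a)] On $\Omega$, the weight $\vke$ is smooth and strictly
plurisubharmonic, and $\det(\ddb\vke)=e^{\vke}$.
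\item[(b)] Every plurisubharmonic weight is at most $\vke$ plus a constant.
\item[(c)] $\int_Xe^{\vke}\,dV=\pi^n\vol(K_X)/n!$.
\end{enumerate}
For projective $X$ this is \cite[Theorem D]{BEGZ}, with smoothness coming from
\cite{EGZ} and \cite{BCHM}. In general $X$ is Moishezon, and we pass to a
projective modification, which has the same plurisubharmonic weights. The form
$e^{\vke}dV$ is the \emph{singular K\"ahler--Einstein volume form}. After
shrinking $\Omega$ we also have:
\begin{enumerate}
\item[(d)] There is a plurisubharmonic weight $\psi\le\vke$, smooth on $\Omega$,
with $\ddb\psi\ge c\,\omega_X$, such that $\psi-\vke\to-\infty$ at
$X\setminus\Omega$.
\end{enumerate}
Indeed, $K_X$ has a strictly positively curved singular metric which is smooth
off an analytic set \cite{JS,D1}. We add a small multiple of a
quasi-plurisubharmonic function which is smooth on $\Omega$ and has poles along
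$X\setminus\Omega$ \cite[Lemma 2.1]{DP}, and use (b).

\begin{theorem}\label{compact}
Let $X$ be a compact complex manifold with any Hermitian metric, and let $B>0$.
If $X$ is of general type, then $\mu_N\,dV$ converges to the singular
K\"ahler--Einstein volume form, locally uniformly on $\Omega$ and in $L^1(X)$.
Otherwise it converges uniformly to zero. In all cases,
\[
\vol(K_X)=\frac{n!}{\pi^n}\lim_{N\to\infty}\int_X\mu_N\,dV .
\]
\end{theorem}

\begin{proof}
We begin with upper bounds. For $R\ge1$, consider the equation
\[
\min\{\cL(\gamma,\ddb v):R^{-1}\omega_X\le\gamma\le R\,\omega_X\}=v,
\]
where the minimum is taken at each point. For the function
$v-\log\det\omega_X$, this is a uniformly elliptic concave Bellman equation with
smooth coefficients on a closed manifold, and its zero order term has the sign
required by the maximum principle. By the Evans--Krylov theory
\cite[Chapter 17]{GT} it has a unique $C^2$ solution $v_R$, and $v_R$ decreases
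as $R$ increases.

Let $a>0$. Near each point there is a smooth metric $\gamma$ with
$\cL(\gamma,\ddb v_R)<v_R+a$. Since $\cL$ is convex in $\gamma^{-1}$, a
partition of unity gives such a metric on all of $X$. Theorem \ref{main}(2) then
applies to any smooth weight sufficiently $C^2$-close to $v_R+2a$. Hence
\begin{equation}\label{vR}
\limsup_{N\to\infty}E_N0\le v_R\quad\text{uniformly on $X$, for each $R$.}
\end{equation}

Let $v_\infty=\lim v_R$. For each smooth metric $\gamma$ and all large $R$, the
weight $v_R$ is a subsolution of the linear equation $\cL(\gamma,\ddb v)=v$. So
either $v_\infty\equiv-\infty$, or $v_\infty$ is locally integrable, equals its
essential upper limit at every point, and satisfies
\begin{equation}\label{vinf}
\cL(\gamma,\ddb v_\infty)\ge v_\infty
\end{equation}
in the sense of distributions, for every $\gamma$. In the second case, replace
$\gamma$ by $t\gamma$, multiply by $t$, and let $t\to0$. We get
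$\tr_\gamma\ddb v_\infty\ge0$ for all $\gamma$, so $v_\infty$ is
plurisubharmonic. Applying \eqref{vinf} to a countable dense set of metrics
shows that the absolutely continuous part of $\ddb v_\infty$ has determinant at
least $e^{v_\infty}>0$ almost everywhere.

By Popovici's theorem \cite[Theorem 1.3]{Po}, a line bundle on a compact complex
manifold is big if it has a curvature current $\Theta\ge0$ with
$\int\Theta_{\mathrm{ac}}^n>0$. So if $X$ is not of general type, then
$v_\infty\equiv-\infty$. In that case \eqref{vR} and Dini's theorem show that
$\mu_N\to0$ uniformly.

Now let $X$ be of general type. We claim that $v_\infty\le\vke$ on $\Omega$, and
may assume $v_\infty\not\equiv-\infty$. For $0<a<1$, the function
\[
u=(1-a)(v_\infty-\vke)+a(\psi-\vke)
\]
is upper semicontinuous on $\Omega$ and tends to $-\infty$ at
$X\setminus\Omega$, by (b) and (d). The inequality \eqref{vinf} is local, so we
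may use it on $\Omega$ with $\gamma=\ddb\vke$. By (a) it gives
\[
\tr_\gamma\ddb u\ge(1-a)(v_\infty-\vke)-an\ge u-an .
\]
The maximum principle yields $u\le an$, and the claim follows as $a\to0$. By
\eqref{vR} and Dini's theorem, $\limsup E_N0\le\vke$ locally uniformly on
$\Omega$.

For the lower bound, put
\[
v=(1-a)\vke+a\psi+n\log(1-a),\qquad
\gamma=(1-a)\chi\,\ddb\vke+ac\,\omega_X .
\]
Here $\chi:X\to[0,1]$ is smooth, has compact support in $\Omega$, and equals $1$
on the compact subset $\{v\ge\log\det(ac\,\omega_X)\}$ of $\Omega$. Then
$\gamma$ is a smooth Hermitian metric on $X$ and $\ddb v\ge\gamma$. Where
$\chi=1$ we have $\log\det\gamma\ge n\log(1-a)+\vke\ge v$, and elsewhere
$\log\det\gamma\ge\log\det(ac\,\omega_X)>v$. Theorem \ref{main}(1) applies, and
letting $a\to0$ we get $\liminf E_N0\ge\vke$ locally uniformly on $\Omega$.

Finally, $\mu_N\le e^{v_1+1}$ for large $N$ by \eqref{vR}. Dominated convergence
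and (c) give the remaining assertions.
\end{proof}

\section{The K\"ahler--Ricci flow as an envelope}

If $\omega$ is a K\"ahler form, the usual envelope of $T_\omega$ is zero, and it
is attained by the constant discs. The envelopes of order $N$ carry much more
information.

\begin{theorem}\label{flow}
Let $(X,\omega)$ be a compact K\"ahler manifold and let $B>0$. Let $\omega_t$,
$0\le t<t_{\max}$, be the maximal solution of
$\partial_t\omega_t=-\Ric\omega_t$ with $\omega_0=\omega$. For $0<t<t_{\max}$,
the weights $E_N(T_\omega/t)$ converge uniformly on $X$ to
\[
v_t=n-n\log t+\frac1t\int_0^t\log\det\omega_s\,ds,
\qquad\text{and}\qquad\omega_t=\omega+t\,\ddb v_t .
\]
If $c_1(X)=0$ in real cohomology, then the Ricci-flat metric in the class of
$\omega$ is
\[
\lim_{t\to\infty}\Big(\omega+t\,\ddb\lim_{N\to\infty}E_N(T_\omega/t)\Big).
\]
\end{theorem}

\begin{proof}
The family $s\mapsto\omega_{ts}/t$ solves the flow equation with initial metric
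$\omega/t$ and exists beyond $s=1$. Theorem \ref{main}(3) gives the convergence.
Moreover, $t\,\ddb v_t=\int_0^t\theta_{\omega_s}\,ds=\omega_t-\omega$. When
$c_1(X)=0$, the flow exists for all time and converges to the Ricci-flat metric
by Cao's theorem \cite{C}.
\end{proof}

The bound $B$ is used in an essential way in Section 3, where it prevents the
discs from bubbling. We do not know whether Theorems \ref{compact} and
\ref{flow} remain true with $B=\infty$ on manifolds that are not hyperbolic.

\end{document}
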